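\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{esint}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}

\title{The long-range discrete Gaussian model at every temperature:\\
invisibility of the integers on the line\\ and localization in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider integer-valued Gaussian interfaces whose coupling constants $J$ have infinite second moment, and answer two questions of Garban. On the line, for $J(x)\sim|x|^{-\alpha}$ with $2<\alpha\le3$, we prove that at every temperature the chain has the same scaling limit as the real-valued chain, with the same constant. This was known only at high temperature, for $\alpha<3$ and special couplings. Among couplings with finite first moment, the integers are invisible exactly when the second moment is infinite. In the plane the same condition has the opposite effect: it is necessary and sufficient for localization at every temperature. In particular, there is no roughening transition for $J(x)\sim|x|^{-4}$, and in this case the variance of the height is asymptotic to $\log(1/\beta)/(2\pi^2\beta)$ as the inverse temperature $\beta$ tends to $0$. The proofs adapt the separation of short and long ranges used by Braides, Mannella and Schiavoni Piazza for periodic fractional energies.

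\smallskip\noindent{\bf Keywords:} discrete Gaussian model; long-range interactions; invariance principle; roughening transition; Gagliardo seminorm; averaging.

\smallskip\noindent{\bf MSC 2020:} 60K35, 82B20, 82B41, 60F17
\end{abstract}

\section{Introduction}
Two features of a random interface compete in the model studied here. The heights are integers, which amounts to a periodic structure at the microscopic scale. The interaction decays so slowly that most of the energy of a smooth profile is stored in long bonds. We ask what remains of the first feature, at large scales, in the presence of the second.

Let $d\in\{1,2\}$. Throughout the paper, $J:\Z^d\to[0,\infty)$ is even and summable, and its support generates $\Z^d$. For $\beta>0$ we set
\[
Q(h)=\beta\sum_{x,y\in\Z^d}J(x-y)\,|h(x)-h(y)|^2,\qquad m_2=\sum_{x\in\Z^d}|x|^2J(x)\in(0,\infty].
\]
The \emph{discrete Gaussian model} in $\Lambda_N=\{-N,\dots,N\}^d$ is the random function $\phi_N:\Z^d\to\Z$ that vanishes outside $\Lambda_N$ and whose law is proportional to $e^{-Q(\phi)/2}$. With real heights, the same weight defines a Gaussian field $\varphi_N$. The basic example is $J(x)=|x|^{-\alpha}$, for which $m_2=\infty$ if and only if $\alpha\le d+2$.

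For $d=1$ the model goes back to Kjaer and Hilhorst \cite{KH} and to Fr\"ohlich and Zegarlinski \cite{FZ}. Garban \cite{Gar} proved that, for $2\le\alpha<3$, for particular couplings $J(x)\sim c|x|^{-\alpha}$ and for small $\beta$, the fields $\phi_N$ and $\varphi_N$ have the same scaling limit. He called this the \emph{invisibility of the integers}. He conjectured that for $2<\alpha<3$ it holds at every temperature \cite[Open Problem 3]{Gar}, expected the particular form of the couplings to be irrelevant, and made no conjecture for $\alpha=3$. For $d=2$ he showed that the variance of $\phi_N(0)$ diverges at high temperature when $\alpha>4$. At $\alpha=4$ he obtained the upper bound $C\beta^{-1}\log\log N$, and asked whether there is a phase transition; see the question following \cite[Proposition 1.5]{Gar}.

We approach these questions with an idea from homogenization. By the theorem of Bourgain, Brezis and Mironescu \cite{BBM}, the Gagliardo energy with kernel $(1-s)|x-y|^{-d-2s}$ converges to a multiple of the Dirichlet integral as $s\to1$. Braides, Mannella and Schiavoni Piazza \cite{BMS} inserted a periodic coefficient in this energy and sorted the interactions by their range. They found that the microstructure produces a corrector only at ranges below its period, while at longer ranges it is simply averaged. Since the energy is spread evenly over logarithmic scales, each effect enters the limit with the weight of the scales on which it acts.

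Let the integer constraint play the part of the periodic coefficient. A smooth profile of width $L$ feels a stiffness of order
\[
\kappa(L)=\beta\sum_xJ(x)\min\{|x|,L\}^2 ,
\]
and the bonds of length at most $\ell$ contribute to it an amount that is bounded in $L$. Suppose that the constraint acts on the stiffness only through these bonds. If $m_2=\infty$, then the effective stiffness is asymptotic to $\kappa(L)$, however strong the action may be. On the line this suggests that the integers are invisible. In the plane, where the Dirichlet integral is scale invariant, the stiffness acts as an inverse temperature. Large scales should then be in the low-temperature phase for every $\beta$. Our two theorems confirm these predictions.

To state the first one, let $2<\alpha\le3$ and set
\[
a_N=\begin{cases}N^{\alpha-2}&\text{if }\alpha<3,\\[1mm] N/\log N&\text{if }\alpha=3,\end{cases}
\qquad
\cE_\alpha(H)=\begin{cases}\displaystyle\iint_{\R^2}\frac{|H(s)-H(t)|^2}{|s-t|^\alpha}\,ds\,dt&\text{if }\alpha<3,\\[3mm]
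\displaystyle2\int_\R|H'|^2dt&\text{if }\alpha=3.\end{cases}
\]
We denote by $\Phi$ the centred continuous Gaussian process on $[-1,1]$ such that
\begin{equation}\label{Phi}
\Var\sum_jc_j\Phi(t_j)=\sup\Big\{2\sum_jc_jH(t_j)-\beta\,\cE_\alpha(H):\ H\in C_c^\infty(-1,1)\Big\}.
\end{equation}
It is a multiple of the fractional Gaussian field with zero exterior condition and Hurst index $(\alpha-2)/2$, see \cite{LSSW}. For $\alpha=3$ it is a Brownian bridge.

\begin{theorem}[Invisibility of the integers]\label{t:line}
Let $d=1$, let $\sum_x|x|J(x)<\infty$, and let $\beta>0$ be arbitrary.
\begin{enumerate}
\item[(i)] Suppose that $|x|^\alpha J(x)\to1$ as $|x|\to\infty$, with $2<\alpha\le3$. Then the linearly interpolated processes $a_N^{-1/2}\phi_N(N\,\cdot)$ and $a_N^{-1/2}\varphi_N(N\,\cdot)$ both converge in law to $\Phi$ in $C([-1,1])$. The moments of their finite-dimensional distributions converge as well.
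\item[(ii)] Suppose that $m_2=\infty$. Let $H\in C_c^\infty(-1,1)$ be nonzero and let $h_N=H(\cdot/N)$. Then $Q(\phi_N,h_N)/Q(h_N)^{1/2}$ converges in law to a standard Gaussian variable, which is the exact law of $Q(\varphi_N,h_N)/Q(h_N)^{1/2}$.
\item[(iii)] Suppose that $m_2<\infty$. Then there is $c=c(\beta,J)>0$ such that
\[
\Var\langle\phi_N,f\rangle\le(1-c)\Var\langle\varphi_N,f\rangle\qquad\text{for all $N$ and all }f:\Lambda_N\to\R .
\]
\end{enumerate}
\end{theorem}

Here $Q(\cdot,\cdot)$ is the bilinear form of $Q$. For example, at $\alpha=3$ part (i) gives $\Var\phi_N(0)\sim N/(4\beta\log N)$ for every $\beta$. Parts (ii) and (iii) show that the divergence of $m_2$ is the exact criterion for invisibility, with no regularity assumption on $J$.

\begin{theorem}[Absence of a rough phase]\label{t:plane}
Let $d=2$ and $V(\beta)=\sup_N\Var\phi_N(0)$.
\begin{enumerate}
\item[(i)] We have $V(\beta)<\infty$ for every $\beta>0$ if and only if $m_2=\infty$.
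\item[(ii)] If $|x|^4J(x)\to1$ as $|x|\to\infty$, then
\[
V(\beta)=\big(1+o(1)\big)\frac{\log(1/\beta)}{2\pi^2\beta}\qquad\text{as }\beta\to0 .
\]
\end{enumerate}
\end{theorem}

The formula in (ii) comes from the distribution of the energy over scales. For the kernel $|x|^{-4}$, each dyadic range of bonds adds the same amount, of order $\beta$, to the stiffness. The real field is delocalized, and its fluctuations up to scale $L$ have variance about $(2\pi^2\beta)^{-1}\log\log L$. The integer field reproduces them as long as $\beta\log L$ is small, and it is flat beyond a scale with $\log L=\beta^{-1+o(1)}$. The threshold $\beta\log L\approx1$ is the counterpart of the critical scaling in \cite{BMS}, with $\beta$ in place of $1-s$ and $1/L$ in place of the period.

\smallskip
What we take from \cite{BMS} is the decomposition by range and the count of logarithmic scales. The blow-up and periodization arguments of that paper concern minimizers, and we need substitutes that work for Gibbs measures.

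On the line, we write a smooth profile as a linear combination of integer plateaus, and use a variance bound in the style of Barankin, Hammersley, Chapman and Robbins \cite{Bar,Ham,CR}. It shows that the integer constraint costs no more than replacing the interaction $t$ of two plateaus by $\sinh t$. The difference is large only when their endpoints are close, and these short ranges add a bounded stiffness.

In the plane, an inequality of Regev and Stephens-Davidowitz \cite{RS} bounds the variance of the integer field by the error made in recovering the real field from its values modulo $1$. We dominate the real field by a very stiff long-range field plus a short-range field of large variance. The latter averages out on large blocks. The former is then recovered by the two-replica Peierls argument of Garban and Sep\'ulveda \cite{GS}. A similar passage from a problem of statistical inference to a model without disorder appears, for the XY model, in the work of Garban and Spencer \cite{GSp}.

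Theorem \ref{t:line} does not cover the inverse-square chain, whose first moment is infinite and which does have a phase transition \cite{FZ}. When $m_2<\infty$ we prove that the integers are visible, but we do not identify the scaling limit.

\subsection*{Comparison with earlier results}
At arbitrary temperature, Coquille, van Enter, Le Ny and Ruszel \cite{CELR} proved that the chain is delocalized for $\alpha>2$. Coquille, Dario and Le Ny \cite{CDL} then showed that $\Var\phi_N(0)$ has order $a_N$ for $2<\alpha\le3$. For large $\beta$ their lower and upper constants are $ce^{-C\beta}$ and $C/\beta$, and they point out that closing this gap is a simpler form of Garban's problem. Theorem \ref{t:line} gives the exact asymptotic constant and the limit process. Visibility for $\alpha>3$ was proved in \cite{Gar} for large $\beta$ and expected there for all $\beta$. For the chain in a random external field, a scaling limit of the height at the origin was recently obtained by Chalhoub, Dario, Faipeur and Le Ny \cite{CDFL}.

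In the plane, finite-range models are rough at high temperature by the theorem of Fr\"ohlich and Spencer \cite{FS}, and their scaling limit in that regime was found in \cite{BPR}. The ``only if'' part of Theorem \ref{t:plane}(i) follows from \cite{FS} by comparison, as in \cite{Gar}. If the random walk with jump rates $J$ is transient, as for $\alpha<4$, then the real field is already localized. The new case is the recurrent one, where localization is caused by the integers. It is akin to Debye screening in planar Coulomb gases \cite{Yang}. Finally, for the kernel $|x|^{-d-2}$ with random coefficients, the logarithmic growth of the stiffness also underlies the homogenization results of \cite{BD,CGW}.

\subsection*{Plan of the paper}
Section \ref{s:prel} collects the facts on Gaussian measures on lattices that we use, and some estimates on the Fourier symbol of $Q$. In Section \ref{s:lower} we bound the fluctuations from below. This is the main step on the line, and in the plane it deals with the scales at which the stiffness is still small. In Section \ref{s:upper} we bound them from above and complete the proofs. Most of that section is devoted to localization in the plane.

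\section{Notation and preliminary results}\label{s:prel}
We write $\langle f,h\rangle=\sum_xf(x)h(x)$. The same letter denotes a quadratic form $A(h)$, its bilinear form $A(h,h')$ and its operator $Ah$. The torus $\T^d$ is identified with $[-\pi,\pi)^d$, and $\fint$ is the integral over $\T^d$ for the normalized Lebesgue measure. We set $\hat f(p)=\sum_xf(x)e^{ip\cdot x}$, and we call $f$ \emph{neutral} if it has finite support and zero sum. The constants $c,C>0$ may change from line to line.

\subsection{Gaussian measures on lattices}
Let $A$ be a positive definite form on $\R^n$. We denote by $\E_A$ the expectation for the law on $\Z^n$ proportional to $e^{-A(\phi)/2}$, and by $\Sigma_A(f)=\E_A\langle\phi,f\rangle^2$ its covariance. The following inequalities are proved in \cite{RS}; for (a) see also \cite{FP}.

\begin{theorem}[Regev and Stephens-Davidowitz]\label{t:RS}
\hfill
\begin{enumerate}
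\item[(a)] If $A\le A'$, then $\Sigma_{A'}\le\Sigma_A$.
\item[(b)] For every $a\in\R^n$, the law on $\Z^n+a$ proportional to $e^{-A(\phi)/2}$ satisfies $\Var\langle\phi,f\rangle\ge\Sigma_A(f)$ for all $f$.
\end{enumerate}
\end{theorem}

It follows from (a) that conditioning $\phi$ to lie in a linear subspace does not increase its covariance: add to $A$ a large multiple of the squared distance from the subspace, and pass to the limit.

The next lemma is the classical duality. It shows that a linear statistic is almost Gaussian as soon as it has almost the Gaussian variance.

\begin{lemma}\label{l:dual}
Let $A^*=4\pi^2A^{-1}$. For every $f\in\R^n$,
\begin{gather}
A^{-1}(f)-\Sigma_A(f)=4\pi^2\,\Sigma_{A^*}(A^{-1}f)\ge0,\label{dual}\\
1-\tfrac12\big(A^{-1}(f)-\Sigma_A(f)\big)\le e^{-A^{-1}(f)/2}\,\E_Ae^{\langle\phi,f\rangle}\le1.\label{laplace}
\end{gather}
\end{lemma}
\begin{proof}
Completing the square and using the Poisson summation formula, we get
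\[
e^{-A^{-1}(f)/2}\,\E_Ae^{\langle\phi,f\rangle}
=\frac{\sum_\phi e^{-A(\phi-A^{-1}f)/2}}{\sum_\phi e^{-A(\phi)/2}}
=\E_{A^*}\cos\big(2\pi\langle\phi,A^{-1}f\rangle\big).
\]
The terms of second order in $f$ give \eqref{dual}. Then \eqref{laplace} follows from $1-t^2/2\le\cos t\le1$.
\end{proof}

Let $D(h)=\sum_x\sum_{j=1}^d|h(x+e_j)-h(x)|^2$ be the nearest-neighbour energy. We need the following result only in Section \ref{s:lowerplane}. It is the second-order term of the Fr\"ohlich--Spencer lower bound on Laplace transforms \cite{FS}. See \cite{KP} for an exposition, and \cite{Wir,GS} for zero boundary conditions.

\begin{theorem}[Fr\"ohlich and Spencer]\label{t:FS}
Let $d=2$. For every $\delta>0$ there is $t_\delta>0$ with the following property. If $0<t\le t_\delta$, $L\ge1$, and $A$ is the restriction of $tD$ to the functions vanishing outside $\Lambda_L$, then $\Sigma_A\ge(1-\delta)A^{-1}$.
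\end{theorem}

\subsection{Asymptotics of the energy}
We have $Q(h)=\fint\sigma|\hat h|^2$ and $D(h)=\fint\lambda|\hat h|^2$, where
\[
\sigma(p)=2\beta\sum_xJ(x)\big(1-\cos(p\cdot x)\big),\qquad\lambda(p)=\sum_{j=1}^d(2-2\cos p_j).
\]
Note that $c|p|^2\le\lambda(p)\le|p|^2$. Each $e_j$ is a finite sum of vectors in the support of $J$, so $\sigma\ge c\beta\lambda$. If $m_2<\infty$, then also $\sigma\le C\beta\lambda$. Here $c$ and $C$ depend only on $J$.

Let $Q_N$ be the restriction of $Q$ to the functions vanishing outside $\Lambda_N$. The covariances of $\varphi_N$ and $\phi_N$ are $G_N=Q_N^{-1}$ and $\Sigma_N=\Sigma_{Q_N}$. They are applied to a function on $\Z^d$ by restricting it to $\Lambda_N$. By \eqref{dual} and Parseval's identity,
\begin{equation}\label{green}
\Sigma_N(f)\le G_N(f)=\max_{\operatorname{supp}h\subset\Lambda_N}\big\{2\langle f,h\rangle-Q(h)\big\}\le\fint\frac{|\hat f|^2}{\sigma},
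\end{equation}
and the last integral is finite if $f$ is neutral.

Suppose now that $|x|^\alpha J(x)\to1$. As $p\to0$,
\begin{equation}\label{symbol}
\frac{\sigma(p)}\beta\sim
\begin{cases}
c_\alpha|p|^{\alpha-1}&\text{if }d=1,\ 2<\alpha<3,\\
2|p|^2\log(1/|p|)&\text{if }d=1,\ \alpha=3,\\
\pi|p|^2\log(1/|p|)&\text{if }d=2,\ \alpha=4,
\end{cases}
\end{equation}
where $c_\alpha=2\int_\R(1-\cos t)|t|^{-\alpha}dt$. The first line is the convergence of a Riemann sum. In the other two cases $\sigma(p)/\beta=\sum_{|x|\le1/|p|}J(x)(p\cdot x)^2+O(|p|^2)$, and the sum is compared with an integral. Setting $c_3=2$, we have
\begin{equation}\label{Efourier}
\cE_\alpha(H)=\frac{c_\alpha}{2\pi}\int_\R|k|^{\alpha-1}|\hat H(k)|^2dk\qquad(2<\alpha\le3).
\end{equation}

The last lemma of this section is a standard discrete-to-continuum statement. For $\alpha=3$ it is a lattice version of the Bourgain--Brezis--Mironescu formula.

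\begin{lemma}\label{l:energy}
Let $d=1$ and $|x|^\alpha J(x)\to1$, with $2<\alpha\le3$, and let $N\ge2$.
\begin{enumerate}
\item[(a)] If $|x-y|\le3N$, then $G_N(\delta_x-\delta_y)\le Ca_N(|x-y|/N)^{(\alpha-2)/2}$.
\item[(b)] If $H\in C_c^\infty(-1,1)$, then $a_NQ(H(\cdot/N))\to\beta\cE_\alpha(H)$.
\item[(c)] If $h_N$ vanishes outside $\Lambda_N$ and the linear interpolations $h_N(N\,\cdot)$ converge uniformly to $H$, then $\liminf a_NQ(h_N)\ge\beta\cE_\alpha(H)$. The same holds along subsequences.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $r=|x-y|\ge1$. By \eqref{green}, the left-hand side in (a) is at most $C\fint\min\{1,r^2p^2\}/\sigma(p)$. By \eqref{symbol}, this is at most $Cr^{\alpha-2}$ if $\alpha<3$, and at most $Cr/\log(1+r)$ if $\alpha=3$. This proves (a).

For the other two claims we write
\[
a_NQ(h_N)=\frac1{2\pi}\int_{-\pi N}^{\pi N}Na_N\,\sigma(k/N)\,\big|N^{-1}\hat h_N(k/N)\big|^2dk .
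\]
By \eqref{symbol}, $Na_N\sigma(k/N)$ tends to $\beta c_\alpha|k|^{\alpha-1}$ and is at most $C(1+k^2)$. Moreover $N^{-1}\hat h_N(k/N)\to\hat H(k)$ for every $k$. Thus (c) follows from Fatou's lemma and \eqref{Efourier}. In case (b), two summations by parts give $|N^{-1}\hat h_N(k/N)|\le C(1+k^2)^{-1}$, and dominated convergence applies.
\end{proof}

\section{Lower bounds}\label{s:lower}

\subsection{The line}
The variance of a real Gaussian vector is given by the variational formula in \eqref{green}. We begin with a substitute for it that uses only integer shifts.

\begin{lemma}[Integer shifts]\label{l:shift}
Let $A$ be a positive definite form on $\R^n$. Let $h=\sum_ac_av_a$ be a finite sum with $c_a\in\R$ and $v_a\in\Z^n$. Then, for every $f\in\R^n$,
\[
\Sigma_A(f)\ge2\langle f,h\rangle-\sum_{a,b}c_ac_b\sinh A(v_a,v_b).
\]
\end{lemma}
\begin{proof}
For $v\in\Z^n$ let $W_v=\exp(A(\phi,v)-A(v)/2)$. Shifting the summation variable gives $\E_A[F(\phi)W_v]=\E_AF(\phi+v)$. In particular $\E_AW_v=1$ and $\E_A[\langle\phi,f\rangle W_v]=\langle v,f\rangle$. Also $W_vW_{v'}=e^{A(v,v')}W_{v+v'}$. The variables $S_v=(W_v-W_{-v})/2$ therefore satisfy
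\[
\E_A[\langle\phi,f\rangle S_v]=\langle v,f\rangle,\qquad\E_A[S_vS_{v'}]=\sinh A(v,v').
\]
It remains to expand the inequality $\E_A\big(\langle\phi,f\rangle-\sum_ac_aS_{v_a}\big)^2\ge0$.
\end{proof}

For the rest of this subsection, $d=1$ and $\sum|x|J(x)<\infty$. We express the energy through the increments $\nabla h(i)=h(i+1)-h(i)$. Exactly $(r-|i-j|)_+$ bonds of length $r$ span both edges $\{i,i+1\}$ and $\{j,j+1\}$. Hence
\begin{equation}\label{R}
Q(h)=\sum_{i,j}R(i-j)\nabla h(i)\nabla h(j),\qquad R(m)=2\beta\sum_{r\ge1}J(r)(r-|m|)_+ .
\end{equation}
The function $R$ is finite, and it decreases to $0$ as $|m|\to\infty$.

The gradients of the functions vanishing outside $\Lambda_N$ are the vectors with zero sum on $I_N=\{-N-1,\dots,N\}$, a set of $n=2N+2$ points. For such vectors a constant may be subtracted from the kernel in \eqref{R}. We may thus replace $R$ by
\[
R_N(m)=2\beta\sum_{r\ge1}J(r)\big(\min\{r,n\}-|m|\big)_+ ,
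\]
which equals $R(m)-R(n)$ for $|m|\le n$. Note that $0\le R_N\le R$, and that
\[
\kappa_N:=\sum_{m\in\Z}R_N(m)=2\beta\sum_{r\ge1}J(r)\min\{r,n\}^2
\]
is the stiffness at scale $N$.

The next lemma separates the ranges. Those below $\ell$ may change the stiffness by $C\ell$, while those above $\ell$ change it only by a small fraction of $\kappa_N$.

\begin{lemma}[Short and long ranges]\label{l:split}
There is $C=C(\beta,J)$ such that, for all integers $N,\ell\ge1$ and all real functions $f,h$ vanishing outside $\Lambda_N$,
\[
\Sigma_N(f)\ge2\langle f,h\rangle-Q(h)-C\big(\ell+R(\ell)^2\kappa_N\big)D(h).
\]
\end{lemma}
\begin{proof}
For $i,j\in I_N$, let $v_{ij}$ be the function vanishing outside $\Lambda_N$ with $\nabla v_{ij}=\delta_i-\delta_j$. It is integer valued. Set $g=\nabla h$. Since $\sum_ig_i=0$, a comparison of gradients shows that
\[
h=\sum_{i,j\in I_N}\frac{g_i}n\,v_{ij}.
\]
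We apply Lemma \ref{l:shift} to this decomposition. The numbers
\[
t=Q(v_{ij},v_{i'j'})=R_N(i-i')-R_N(i-j')-R_N(j-i')+R_N(j-j')
\]
satisfy $|t|\le2R(0)$, so that $|\sinh t-t|\le C|t|^3$. The linear terms add up to $Q(h)$. The remaining terms are bounded in absolute value by
\begin{equation}\label{cubes}
\frac C{n^2}\sum_{i,j,i',j'}|g_i||g_{i'}|\Big(R_N(i-i')^3+R_N(i-j')^3+R_N(j-i')^3+R_N(j-j')^3\Big).
\end{equation}
Let $\rho_N=\sum_mR_N(m)^3$. By Young's inequality, the first of the four terms contributes at most $C\rho_N\|g\|_2^2$. Each of the others contributes at most $C\rho_N\|g\|_1^2/n\le C\rho_N\|g\|_2^2$. Thus \eqref{cubes} is at most $C\rho_ND(h)$. Finally, splitting the sum at $|m|=\ell$ gives
\[
\rho_N\le(2\ell+1)R(0)^3+R(\ell)^2\kappa_N .\qedhere
\]
\end{proof}

\begin{proposition}\label{p:lowerline}
Let $m_2=\infty$, let $H\in C_c^\infty(-1,1)$ be nonzero, and set $h_N=H(\cdot/N)$. There is a sequence $\theta_N\to0$ such that, for all $f$ and all $t\in\R$,
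\[
\Sigma_N(f)\ge2t\langle f,h_N\rangle-(1+\theta_N)\,t^2Q(h_N).
\]
\end{proposition}
\begin{proof}
The difference quotients $(H(\cdot+s)-H)/s$, $0<s\le2$, are uniformly bounded, uniformly Lipschitz, and supported in $[-3,1]$. Their $L^2$ norms are positive, depend continuously on $s$, and tend to $\|H'\|_2>0$ as $s\to0$. A comparison with Riemann sums then gives, for $N$ large and $1\le r\le2N$,
\[
\sum_x|h_N(x+r)-h_N(x)|^2\ge c\,\frac{\min\{r,n\}^2}N .
\]
This also holds for $r>2N$, when the left-hand side equals $2\|h_N\|_2^2$. Hence $Q(h_N)\ge c\kappa_N/N$. As $D(h_N)\le C/N$, we have $\kappa_ND(h_N)\le CQ(h_N)$. Lemma \ref{l:split}, applied to $th_N$, now gives the claim with
\[
\theta_N=C\big(\ell/\kappa_N+R(\ell)^2\big).
\]
Since $m_2=\infty$, we have $\kappa_N\to\infty$, and it suffices to take $\ell=\lceil\kappa_N^{1/2}\rceil$.
\end{proof}

\subsection{The plane}\label{s:lowerplane}
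Let $d=2$. If $m_2<\infty$, then $Q\le C\beta D$. For small $\beta$, Theorems \ref{t:RS}(a) and \ref{t:FS} give $\Var\phi_N(0)\ge c\beta^{-1}\log N$. This is the ``only if'' part of Theorem \ref{t:plane}(i).

For the kernel $|x|^{-4}$ the same comparison is available in boxes with $\beta\log L$ small, and we use it one scale at a time. By \eqref{symbol} and the positivity of $\sigma$ away from $0$, in this case
\begin{gather}
\sigma(p)\ge c\beta|p|^2\log(10/|p|)\qquad\text{on }\T^2,\label{sigma4}\\
\beta\fint\frac{\mathbf 1_{\{|p|>1/L\}}}{\sigma(p)}\sim\frac{\log\log L}{2\pi^2}\qquad\text{as }L\to\infty.\label{loglog}
\end{gather}
Neither $c$ nor the left-hand side of \eqref{loglog} depends on $\beta$.

\begin{proposition}\label{p:lowerplane}
If $|x|^4J(x)\to1$, then $\displaystyle\liminf_{\beta\to0}\frac{\beta V(\beta)}{\log(1/\beta)}\ge\frac1{2\pi^2}$.
\end{proposition}
\begin{proof}
In this proof $c$ and $C$ depend only on $J$. We may assume that $V(\beta)<\infty$. By Theorem \ref{t:RS}(a), the covariance increases with the domain. Hence $\Sigma_N$ increases to a translation-invariant form $\Sigma$, and $\Sigma_N(f)\le V(\beta)\|f\|_1^2$. By Herglotz's theorem, there is a measure $\nu$ on $\T^2$ of mass $V(\beta)$ such that $\Sigma(f)=\int|\hat f|^2d\nu$ for all summable $f$.

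Apply \eqref{green} to the two discrete derivatives of a finitely supported $g$. This gives $\int|\hat g|^2\lambda\,d\nu\le\fint|\hat g|^2\lambda/\sigma$, also for complex $g$. Taking for $|\hat g|^2$ translated Fej\'er kernels, we see that
\[
\mu:=\frac{dp}{4\pi^2\sigma(p)}-\nu
\]
is a nonnegative measure on $\T^2\setminus\{0\}$. We bound its mass on dyadic annuli.

Let $L\ge2$ and let $h$ vanish outside $\Lambda_L$. By the triangle and Poincar\'e inequalities, $\|h(\cdot+x)-h\|_2^2\le C\min\{|x|,L\}^2D(h)$. Summing against $J$, we obtain $Q_L\le A$, where $A$ is the restriction of $tD$ to $\Lambda_L$ and $t=C\beta\log L$. Fix $\delta>0$ and suppose that $t\le t_\delta$. Since $Q_L^*\ge A^*$, formula \eqref{dual} and Theorems \ref{t:RS}(a) and \ref{t:FS} give
\[
Q(h)-\Sigma_L(Qh)=4\pi^2\Sigma_{Q_L^*}(h)\le4\pi^2\Sigma_{A^*}(h)=A(h)-\Sigma_A(Ah)\le\delta A(h).
\]
The function $Qh$ is summable, with Fourier transform $\sigma\hat h$. Therefore
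\begin{equation}\label{defect}
\int_{\T^2\setminus\{0\}}\sigma^2|\hat h|^2d\mu=Q(h)-\Sigma(Qh)\le Q(h)-\Sigma_L(Qh)\le C\delta\beta\,D(h)\log L .
\end{equation}

Choose $h(x)=(1-|x|_\infty/L)_+$, so that $D(h)\le C$ and $\hat h(p)\ge cL^2$ for $|p|\le1/L$. By \eqref{sigma4}, we have $\sigma|\hat h|\ge c\beta\log L$ on the annulus $1/(2L)<|p|\le1/L$. By \eqref{defect}, this annulus has $\mu$-measure at most $C\delta/(\beta\log L)$. The bound applies to $L=2^j$ for $1\le j\le j_0:=\lfloor ct_\delta/\beta\rfloor$. Summing over $j$ and using \eqref{loglog}, we get
\[
V(\beta)\ge\nu\big(2^{-j_0-1}<|p|\le\tfrac12\big)\ge\Big(\frac1{2\pi^2}-C\delta-o(1)\Big)\frac{\log j_0}\beta\qquad\text{as }\beta\to0 .
\]
Since $\log j_0\sim\log(1/\beta)$ and $\delta$ is arbitrary, the proposition follows.
\end{proof}

\section{Upper bounds}\label{s:upper}

\subsection{The line}
When $m_2=\infty$, the bound that matches Proposition \ref{p:lowerline} is provided by the real field.

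\begin{proof}[Proof of Theorem \ref{t:line}(i)]
Fix finitely many $t_j\in[-1,1]$ and $c_j\in\R$. Let $f_N=\sum_jc_j\delta_{\lfloor Nt_j\rfloor}$, and let $\Gamma$ be the supremum in \eqref{Phi}. Proposition \ref{p:lowerline} with $t=a_N$ and Lemma \ref{l:energy}(b) give
\begin{equation}\label{liminf}
\liminf_{N\to\infty}a_N^{-1}\Sigma_N(f_N)\ge\Gamma .
\end{equation}

For the opposite inequality, let $h_N=a_N^{-1}G_Nf_N$, extended by zero. Lemma \ref{l:energy}(a) with $y=N+1$ shows that $a_NQ(h_N)=a_N^{-1}G_N(f_N)$ is bounded. Since
\[
|h_N(x)-h_N(y)|^2\le Q(h_N)\,G_N(\delta_x-\delta_y),
\]
the same lemma shows that the interpolations $h_N(N\,\cdot)$ are uniformly H\"older continuous. Every subsequence thus has a further subsequence along which they converge uniformly to a continuous function $H$ vanishing outside $(-1,1)$. Along it, by Lemma \ref{l:energy}(c),
\[
\limsup a_N^{-1}G_N(f_N)=\limsup\big(2\langle f_N,h_N\rangle-a_NQ(h_N)\big)\le2\sum_jc_jH(t_j)-\beta\cE_\alpha(H).
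\]
The right-hand side is at most $\Gamma$. Indeed, $H$ is a uniform limit of functions in $C_c^\infty(-1,1)$, obtained by mollifying $H(\theta\,\cdot)$ and letting $\theta\downarrow1$. The dilation multiplies $\cE_\alpha$ by $\theta^{\alpha-2}$, and mollification does not increase it.

Together with \eqref{green} and \eqref{liminf}, this proves that $a_N^{-1}\Sigma_N(f_N)$ and $a_N^{-1}G_N(f_N)$ both tend to $\Gamma$. By \eqref{laplace},
\[
\E\exp\big(s\,a_N^{-1/2}\langle\phi_N,f_N\rangle\big)\to e^{s^2\Gamma/2}\qquad\text{for every }s\in\R .
\]
So the finite-dimensional distributions converge, and so do their moments. By the upper bound in \eqref{laplace} and Lemma \ref{l:energy}(a), for every integer $k\ge1$ and $|x-y|\le3N$,
\[
\E\big|a_N^{-1/2}(\phi_N(x)-\phi_N(y))\big|^{2k}\le C_k\big(|x-y|/N\big)^{k(\alpha-2)/2}.
\]
Since $\phi_N(N+1)=0$, Kolmogorov's criterion gives tightness. The same limits and bounds hold for $\varphi_N$.
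\end{proof}

\begin{proof}[Proof of Theorem \ref{t:line}(ii)]
Let $t=Q(h_N)^{-1/2}$ and $f=tQ_Nh_N$. Then $\langle\phi_N,f\rangle$ is the variable in the statement, and $G_N(f)=1$. Proposition \ref{p:lowerline} gives $\Sigma_N(f)\ge1-\theta_N$. We conclude by applying \eqref{laplace} to the multiples of $f$.
\end{proof}

When $m_2<\infty$, we apply Lemma \ref{l:shift} to the dual model instead.

\begin{proof}[Proof of Theorem \ref{t:line}(iii)]
The Fourier transform of $R$ is $\sigma/\lambda$, which now lies between two positive constants $a$ and $b$. The matrix $A=(R(i-j))_{i,j\in I_N}$ therefore satisfies $a\,\Id\le A\le b\,\Id$, and $\|A^*\|\le4\pi^2/a$. By Schur's inequality, the operator norm is submultiplicative under entrywise products. Hence the matrix $(\sinh A^*_{ij})$ has norm at most $K=\sinh(4\pi^2/a)$. Lemma \ref{l:shift}, with the coordinate vectors as $v_a$, gives $\Sigma_{A^*}\ge K^{-1}\Id$. By \eqref{dual}, for all $F\in\R^{I_N}$,
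\[
\Sigma_A(F)\le A^{-1}(F)-\frac{4\pi^2}K\|A^{-1}F\|_2^2\le\Big(1-\frac{4\pi^2}{Kb}\Big)A^{-1}(F).
\]
Given $f$, take $F=A\nabla(G_Nf)$. By \eqref{R}, $\langle\nabla\phi_N,F\rangle=\langle\phi_N,f\rangle$ and $A^{-1}(F)=G_N(f)$. The law of $\nabla\phi_N$ is the law on $\Z^{I_N}$ associated with $A$, conditioned on having zero sum. Thus $\Sigma_N(f)\le\Sigma_A(F)$, and the claim follows.
\end{proof}

\subsection{The plane}
Let $d=2$. We shall use the integer constraint only on a sublattice $B\Z^2$, where $B$ is an integer matrix with $\det B>0$. For $f$ with finite support set $f^B=\sum_xf(x)\delta_{Bx}$. Its Fourier transform is $\hat f(B^Tp)$, so that
\begin{equation}\label{alias}
\fint\frac{|\widehat{f^B}|^2}\sigma=\fint s_B|\hat f|^2,\qquad s_B(k):=\frac1{\det B}\sum_{p\in\T^2:\ B^Tp=k}\frac1{\sigma(p)} .
\end{equation}
For a random field $X$ on $\Z^2$, let $\cF_X$ be the $\sigma$-algebra generated by the increments $X(x)-X(y)$ modulo $1$.

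\begin{lemma}[Reduction to a reconstruction problem]\label{l:recon}
Let $X$ be a centred Gaussian field on $\Z^2$ with $\Var\langle X,f\rangle\ge\fint s_B|\hat f|^2$ for all neutral $f$. Then, for all $N$ and all neutral $f$,
\[
\Sigma_N(f^B)\le\E\Var\big(\langle X,f\rangle\,\big|\,\cF_X\big).
\]
\end{lemma}
\begin{proof}
By \eqref{green} and \eqref{alias}, the covariance of $X$ dominates that of $\varphi_N(B\,\cdot)$ on neutral functions. The statement only involves the increments of $X$. We may therefore assume that $X=\varphi_N(B\,\cdot)+\omega$, where $\omega$ is a centred Gaussian field independent of $\varphi_N$.

Given that $\varphi_N=a$ modulo $1$, the law of $\varphi_N$ is the law on $\Z^{\Lambda_N}+a$ proportional to $e^{-Q/2}$. Theorem \ref{t:RS}(b) then yields
\[
\Sigma_N(f^B)\le\E\Var\big(\langle\varphi_N,f^B\rangle\,\big|\,\varphi_N\bmod1\big)
=\E\Var\big(\langle X,f\rangle\,\big|\,\varphi_N\bmod1,\ \omega\big).
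\]
The last conditioning is finer than $\cF_X$, which proves the lemma.
\end{proof}

We now construct a field $X$ in which short and long ranges are independent. Let $0<\eps<1$ and $v\ge1$, and set
\begin{equation}\label{M}
M=\big\lceil4e^{4\pi^2v}/\eps\big\rceil,\qquad K_b=Mb+\{0,\dots,M-1\}^2\quad(b\in\Z^2).
\end{equation}
Let $D_b$ be the part of $D$ carried by the edges with both endpoints in the block $K_b$. Let $\cN_b$ be the Neumann Green function of $K_b$: it is the inverse of $D_b$ on functions with zero sum, and it vanishes on constants. We recall the standard bound
\begin{equation}\label{neumann}
\cN_b(x,y)\le C\log\frac{4M}{1+|x-y|},
\end{equation}
with $C$ universal. It follows from $\cN_b(x,y)=\int_0^\infty(p_t(x,y)-M^{-2})\,dt$, where $p_t$ is the heat kernel of the block. Indeed $p_t(x,y)\le C(1+t+|x-y|^2)^{-1}$ for $t\le M^2$, and $|p_t(x,y)-M^{-2}|\le CM^{-2}e^{-ct/M^2}$ for $t\ge M^2$.

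For neutral $F$ we write
\[
D^{-1}(F)=\fint\frac{|\hat F|^2}\lambda=\sup_h\big\{2\langle F,h\rangle-D(h)\big\},
\]
where $h$ ranges over finitely supported functions. Let $\Psi$ be the centred Gaussian field with $\Psi(0)=0$ and $\Var\langle\Psi,F\rangle=2\eps D^{-1}(F)$ for neutral $F$. Let $\xi$ be a centred Gaussian field, independent of $\Psi$, whose restrictions to the blocks are independent and have covariance $2\eps\cN_b+v\,\Id$. We define
\begin{equation}\label{X}
X(x)=\Psi(b)+\xi(x)\qquad\text{for }x\in K_b .
\end{equation}

\begin{lemma}[Separation of ranges]\label{l:decomp}
For every neutral $f$, we have $\Var\langle X,f\rangle\ge\fint(\eps/\lambda+v)|\hat f|^2$.
\end{lemma}
\begin{proof}
Let $F(b)=\sum_{x\in K_b}f(x)$. For $h$ with finite support, let $\bar h(b)$ be its average on $K_b$. By Jensen's inequality and the triangle inequality,
\[
\sum_b|\bar h(b+e_j)-\bar h(b)|^2\le M^{-2}\|h(\cdot+Me_j)-h\|_2^2\le\|h(\cdot+e_j)-h\|_2^2 .
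\]
Hence $D(\bar h)\le D(h)$. Also $\sum_bD_b(h)\le D(h)$, and therefore
\begin{align*}
2\langle f,h\rangle-D(h)&\le\Big(2\langle F,\bar h\rangle-\tfrac12D(\bar h)\Big)+\sum_b\Big(2\sum_{x\in K_b}f(x)\big(h(x)-\bar h(b)\big)-\tfrac12D_b(h)\Big)\\
&\le2D^{-1}(F)+2\sum_b\cN_b(f|_{K_b}).
\end{align*}
We take the supremum over $h$, multiply by $\eps$, and add $v\|f\|_2^2$.
\end{proof}

The variance $v$ will be large, so that a single value of $X$ modulo $1$ says almost nothing about $\Psi$. An average over a block, however, determines $\Psi$ modulo $1$ accurately. Define
\[
T_b=\frac1{M^2}\sum_{x\in K_b}\exp\big(2\pi i\,\xi(x)+2\pi^2\Var\xi(x)\big).
\]
The vector $\xi|_{K_b}$ has a density, and $T_b$ is a nonzero real-analytic function of it. So $T_b\ne0$ almost surely, and we may set
\[
\eta(b)=\frac{\arg T_b}{2\pi}\in\big(-\tfrac12,\tfrac12\big],\qquad Y(b)=\Psi(b)+\eta(b).
\]
The variables $\eta(b)$ are independent of each other and of $\Psi$. Replacing $\xi(x)$ by $X(x)-X(0)$ in the imaginary part of the exponent turns $T_b$ into $e^{2\pi i(\Psi(b)-X(0))}T_b$, which is thus $\cF_X$-measurable. It follows that \emph{the increments of $Y$ modulo $1$ are $\cF_X$-measurable}.

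\begin{lemma}[Averaging of the short-range field]\label{l:average}
There is a universal $C$ such that $\PP(|\eta(b)|\ge1/8)\le C\eps$.
\end{lemma}
\begin{proof}
We may assume that $\eps$ is smaller than a universal constant. We have $\E T_b=1$ and
\[
\E|T_b-1|^2=\frac1{M^4}\sum_{x,y\in K_b}\Big(\exp\big(8\pi^2\eps\,\cN_b(x,y)+4\pi^2v\mathbf 1_{\{x=y\}}\big)-1\Big).
\]
Let $r_{xy}=4M/(1+|x-y|)\ge1$. By \eqref{neumann}, and since we may assume $C\eps\le1$, a term with $x\ne y$ is at most $r_{xy}^{C\eps}-1\le C\eps\,r_{xy}$. The average of $r_{xy}$ over all pairs is bounded by a universal constant. The diagonal terms contribute at most $M^{-2}\cdot4Me^{4\pi^2v}$, which is at most $\eps$ by \eqref{M}. Hence $\E|T_b-1|^2\le C\eps$. If $|\eta(b)|\ge1/8$, then $|T_b-1|\ge1/\sqrt2$, and Chebyshev's inequality concludes the proof.
\end{proof}

The next step follows the two-replica argument of \cite{GS}, with the additional errors $\eta$.

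\begin{lemma}[Reconstruction of the long-range field]\label{l:peierls}
There are universal constants $\eps_0\in(0,1)$ and $C$ such that, for $\eps=\eps_0$, all $v\ge1$ and all $b\in\Z^2$,
\[
\E\Var\big(Y(0)-Y(b)\,\big|\,\cF_X\big)\le C .
\]
\end{lemma}
\begin{proof}
Let $(\Psi',\xi')$ be a conditionally independent copy of $(\Psi,\xi)$ given $\cF_X$, and define $\eta'$ and $Y'$ from it. The two pairs have the same unconditional law. The field $Z=Y-Y'$ has integer increments, and the quantity to be bounded equals $\frac12\E|Z(0)-Z(b)|^2$.

Call a nearest-neighbour edge $e$ \emph{good} if $|\nabla_eY|<1/2$ and $|\nabla_eY'|<1/2$, and \emph{bad} otherwise. On a good edge $\nabla_eZ$ is an integer of absolute value less than $1$, so it vanishes. We claim that, if $\eps=\eps_0$ is small enough, then for every finite set $E$ of edges
\begin{equation}\label{bad}
\PP(\text{all edges of $E$ are bad})\le10^{-|E|}.
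\end{equation}

A bad edge $e$ is of at least one of four types: $|\nabla_e\Psi|\ge1/4$; or $|\eta|\ge1/8$ at an endpoint of $e$; or one of these holds for the primed fields. Fix $k$ distinct edges. For each choice of signs, the sum $\sum\pm\nabla_e\Psi$ over these edges has variance at most $2\eps k$, because $\sum\pm\nabla_eh\le(kD(h))^{1/2}$ for every $h$. So the probability that all $k$ edges are of the first type is at most $2^ke^{-k/(64\eps)}$. If they are all of the second type, choose a suitable endpoint of each. There are $2^k$ choices, and each involves at least $k/4$ distinct sites. By Lemma \ref{l:average} and independence, this event has probability at most $2^k(C\eps)^{k/4}$. If all edges of $E$ are bad, at least a quarter of them share a type. A union bound over the type and the subset gives the bound $4\cdot4^{|E|}(C\eps)^{|E|/16}$ for small $\eps$. This proves \eqref{bad}.

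By \eqref{bad}, there is almost surely no infinite self-avoiding dual path crossing only bad edges. By planar duality, the good edges have at most one infinite cluster. Let $\tau_b$ be the least integer $t\ge0$ such that $b+te_1$ belongs to an infinite good cluster. If $\tau_b>t$, then the good clusters of $b,\dots,b+te_1$ form a finite connected set. Its outer boundary is a dual circuit around $b$, of length greater than $t$, crossing only bad edges. There are at most $m3^m$ dual circuits of length $m$ around $b$, so
\[
\PP(\tau_b>t)\le\sum_{m>t}m\,(3/10)^m\le C2^{-t}.
\]
In particular the infinite good cluster exists, and $Z$ takes a constant value $Z_\infty$ on it. The $L^4$ norm of $\nabla_eZ$ is at most twice that of $\nabla_eY$, which is bounded by a universal constant. Summing the increments along the segment from $b$ to $b+\tau_be_1$ and using H\"older's inequality, we get
\[
\|Z(b)-Z_\infty\|_{L^2}\le C\sum_{t\ge0}\PP(\tau_b>t)^{1/4}\le C .
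\]
We apply this at $0$ and at $b$.
\end{proof}

The four lemmas combine into a criterion for localization. It asks for a large stiffness only at long range. The short-range variance $v$ is arbitrary, and it affects only the size of the blocks.

\begin{proposition}\label{p:local}
Suppose that $s_B\le\eps_0/\lambda+v$ on $\T^2\setminus\{0\}$ for some $v\ge1$. Let $M$ be given by \eqref{M} with $\eps=\eps_0$, and let $u=M^{-2}\mathbf 1_{K_0}$. Then, with $C$ universal,
\begin{equation}\label{criterion}
V(\beta)^{1/2}\le C+\Big(\fint\frac{|1-\hat u(B^Tp)|^2}{\sigma(p)}\Big)^{1/2}<\infty .
\end{equation}
\end{proposition}
\begin{proof}
Given $N$, choose $b$ so that $BK_b$ is disjoint from $\Lambda_N$, and let $f=u-M^{-2}\mathbf 1_{K_b}$. Then $f$ is neutral and $\Sigma_N(f^B)=\Sigma_N(u^B)$. By Lemma \ref{l:decomp}, Lemma \ref{l:recon} applies to the field \eqref{X}.

The difference between $\langle X,f\rangle$ and $Y(0)-Y(b)$ consists of two values of $\eta$ and two block averages of $\xi$. The former are bounded by $1/2$. The latter have variance $v/M^2\le1$, since $\cN_b$ vanishes on constants. Now $W\mapsto(\E\Var(W|\cF_X))^{1/2}$ is a seminorm bounded by the $L^2$ norm. Lemma \ref{l:peierls} therefore gives $\Sigma_N(u^B)\le C$. Finally
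\[
\Sigma_N(\delta_0)^{1/2}\le\Sigma_N(u^B)^{1/2}+\Sigma_N(\delta_0-u^B)^{1/2},
\]
and we apply \eqref{green} to the neutral function $\delta_0-u^B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:plane}(i)]
The ``only if'' part was proved in Section \ref{s:lowerplane}. Let $m_2=\infty$ and $\beta>0$. Consider the matrices $S_\ell=\sum_{|x|\le\ell}J(x)\,x\otimes x$. They increase with $\ell$, they are positive definite for large $\ell$, and their traces diverge. Hence $\det S_\ell\to\infty$. We fix $\ell$ so that $S=S_\ell$ satisfies $\beta\sqrt{\det S}\ge4/\eps_0$. Since $1-\cos t\ge t^2/4$ for $|t|\le1$,
\[
\sigma(p)\ge\tfrac\beta2\,p\cdot Sp\qquad\text{for }|p|\le1/\ell .
\]
Let $B$ be obtained from $tS^{1/2}$ by rounding its entries to integers. For large $t$ we have $\det B>0$ and $(\det B)\,B^{-1}SB^{-T}\ge\frac12\sqrt{\det S}\,\Id$. For $k$ near $0$, the term $p=B^{-T}k$ in \eqref{alias} is then at most
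\[
\frac4{\beta\sqrt{\det S}\,|k|^2}\le\frac{\eps_0}{\lambda(k)},
\]
and the other terms are bounded. Away from $0$ the function $s_B$ is continuous. Thus $s_B\le\eps_0/\lambda+v$ for some finite $v\ge1$, and Proposition \ref{p:local} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:plane}(ii)]
The lower bound is Proposition \ref{p:lowerplane}. For the upper bound we keep track of the scales in the preceding argument. The constants below depend only on $J$, and $\beta$ is small.

Take $B=\ell\,\Id$, with $\ell$ a large integer. The points in \eqref{alias} are $p=(k+2\pi n)/\ell$, for certain $n\in\Z^2$ with $|n|\le\ell$. By \eqref{sigma4}, the term $n=0$ is at most $C_1/(\beta\lambda(k)\log\ell)$. The sum of the others is at most
\[
\frac C\beta\sum_{0<|n|\le\ell}\frac1{|n|^2\log(2\ell/|n|)}\le\frac{C_2}\beta\log\log\ell .
\]
The hypothesis of Proposition \ref{p:local} therefore holds with
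\[
\ell=\big\lceil e^{C_1/(\eps_0\beta)}\big\rceil,\qquad v=\frac{C_2}\beta\log\log\ell .
\]
Set $L=M\ell$. By \eqref{M} we have $c/\beta\le\log L\le C\beta^{-1}\log(1/\beta)$, and hence
\begin{equation}\label{Lscale}
\log\log L\sim\log(1/\beta)\qquad\text{as }\beta\to0 .
\end{equation}

It remains to estimate the integral in \eqref{criterion}. On $\{|p|\le1/L\}$ we have $|1-\hat u(\ell p)|\le CL|p|$. By \eqref{sigma4}, this region contributes at most $C/(\beta\log L)\le C$. On its complement we change variables as in \eqref{alias}. The term $n=0$ is now restricted to $|k|>1/M$, where it is at most $\eps_0/\lambda(k)\le CM^2$. Since $\fint|\hat u|^2=M^{-2}$, we obtain
\[
\fint\mathbf 1_{\{|p|>1/L\}}\frac{|\hat u(\ell p)|^2}{\sigma(p)}\le(CM^2+v)M^{-2}\le C .
\]
By the triangle inequality, \eqref{criterion} becomes
\[
V(\beta)^{1/2}\le C+\Big(\fint\frac{\mathbf 1_{\{|p|>1/L\}}}{\sigma(p)}\Big)^{1/2}.
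\]
In view of \eqref{loglog} and \eqref{Lscale}, this gives $V(\beta)\le(1+o(1))\log(1/\beta)/(2\pi^2\beta)$.
\end{proof}

\end{document}
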